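# The Navier–Stokes equations with a steady force are dynamically universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any viscosity, and any smooth bounded domain or flat torus of dimension two or three. We prove that every finite-dimensional flow, and every finite-parameter family of flows, occurs up to an arbitrarily small $C^r$ error on an exponentially attracting invariant manifold of the Navier–Stokes equations. The force is smooth, independent of time, and supported in a prescribed ball. In particular, the equations have hyperbolic strange attractors with physical SRB measures for open sets of forces. For some forces they have infinitely many physical measures.

## 1. Introduction

Let $d\in\{2,3\}$. Let $\Omega$ be a smooth bounded domain in $\mathbb R^d$ with the no-slip condition, or a flat $d$-torus, on which velocities and forces have mean zero. We study

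$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f(x),\qquad \operatorname{div}u=0 \tag{NS}$$

as a local semiflow on the space $V$ of divergence-free $H^1$ fields satisfying these conditions.

Wang [W] proved that the invariant measures of a second-order scheme for (NS) on $\mathbb T^2$ accumulate on invariant measures of (NS). He asked whether the scheme captures the physically relevant measure, which is generally believed to be unique at large Reynolds number. Behind this lies an older question: which observable long-time statistics can (NS) have? Ruelle and Takens [RT] proposed in 1971 that a steadily forced fluid can settle on a strange attractor.

### Previous results

- Cadiot [C] recently gave a computer-assisted proof of a transverse homoclinic orbit for Kolmogorov flow on $\mathbb T^2$ at $\nu=0.038$, within a symmetry class, and lifted it to $\mathbb T^d$. This gives a horseshoe and positive topological entropy. A horseshoe is of saddle type, so it does not describe the fate of an open set of initial data.
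- Vakulenko [V1, V2] realized all structurally stable dynamics in fluid models coupled to a temperature equation, using Poláčik's method of realization of vector fields [P]. The temperature profile is what controls the spectrum there.
- Torres de Lizaur [TL], building on Tao [T], obtained universality for the Euler equations on specially constructed Riemannian manifolds of high dimension.

To my knowledge, neither universality nor a chaotic attractor with a physical measure was known for (NS) itself, in any domain.

### Results

We treat parameters $s\in\mathbb R^k$ as state variables with $\dot s=0$, and all maps below preserve $s$. Let $Y$ be a vector field $\dot y=Y(y,s)$ on a bounded open set $B\subset\mathbb R^m\times\mathbb R^k$. A local semiflow **$r$-carries** $Y$ if there are an open subset $U$ of its phase space and Lipschitz $C^r$ maps $\Phi:B\to U$, $P:U\to B$ with $P\Phi=\mathrm{id}$, such that:

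- $\Phi$ maps trajectories of $Y$ to solutions, and $P$ maps solutions in $U$ to trajectories of $Y$;
- as long as a solution stays in $U$,
$$\|u(t)-\Phi Pu(t)\|\le Ce^{-rt}\|u(0)-\Phi Pu(0)\|. \tag{1}$$

Thus $\Phi(B)$ is a locally invariant attracting manifold, and $P$ is its asymptotic phase.

**Theorem 1.** Fix $\Omega$, $\nu>0$ and an open ball $O\Subset\Omega$. Let $X:\mathbb R^m\times\mathbb R^k\to\mathbb R^m$ be smooth, let $B$ be a bounded open set, and let $r\ge1$ be an integer. There exist $\tau>0$, forces $f_0,g_1,\dots,g_k\in C_c^\infty(O;\mathbb R^d)$, and an $L^2$ neighbourhood $\mathcal N$ of $f_0$ with the following property. For every $f\in\mathcal N$, equation (NS) with force $f+\sum s_ig_i$, written in the time variable $\tau t$, $r$-carries a vector field $Y$ with
$$\|Y-X\|_{C^r(B)}<1/r.$$

Call an invariant measure *physical* if there is a nonempty open subset of $V$ in which, for every nondegenerate Gaussian measure on $V$, almost every initial datum gives a global solution whose time averages converge weakly to that invariant measure.

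**Corollary 2.** Fix $\Omega$ and $\nu$.

**(a)** Every closed manifold occurs as an attracting invariant manifold of (NS), for a nonempty open set of forces.

**(b)** For every $k\ge1$ there is a nonempty open set of forces for which (NS) has $k$ disjoint uniformly hyperbolic attractors. Each carries a physical SRB measure with positive entropy and $k$ positive Lyapunov exponents.

**(c)** For some $f\in C_c^\infty(O)$, (NS) has infinitely many attracting periodic orbits, and hence infinitely many physical measures.

For $d=2$ the dimension of the global attractor is bounded in terms of the Grashof number [Te]. So (b) shows that uniqueness of the physical measure fails robustly at arbitrarily large Grashof numbers.

Our forces are large and oscillatory, and the attraction is local. We make no claim about a force of fixed shape as $\nu\to0$.

### Method

The main task is to find a steady flow with arbitrarily many neutral modes, all other modes stable, and controlled interactions among the neutral modes.

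Section 3 achieves this for an artificial first-order perturbation of the Stokes operator. Section 4 shows that rapidly oscillating steady flows reproduce that perturbation; the mechanism is the anisotropic kinetic alpha effect of Frisch, She and Sulem [FSS]. Section 5 passes from quadratic systems to all vector fields by slow–fast reductions, in the spirit of [P, V1].

## 2. Models

By scaling we take $\nu=1$. We may shrink $O$, so on the torus we regard it as a small Euclidean ball. Let $\mathbb P$ be the Leray projector and $\mathcal A=\mathbb P\Delta$. Let $n_1,\dots,n_d$ be the standard basis, put $n=n_d$, and write $x=(x',x_d)$.

A *tensor field* $\Lambda$ assigns to each $x$ a linear map from $\mathbb R^d$ to symmetric matrices, smoothly and with compact support in $O$. Define $\Lambda^T$ by $v\cdot\Lambda^TE=(\Lambda v):E$, and set
$$L_\Lambda v=\mathcal Av+\mathbb P\operatorname{div}(\Lambda v),\qquad L_\Lambda^*z=\mathcal Az-\mathbb P(\Lambda^T\nabla z).$$
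On solenoidal $L^p$, $1<p<\infty$, these are lower-order perturbations of the Stokes operator. They are therefore sectorial [G], have compact resolvent, and have spectrum independent of $p$.

Put $\Lambda_cv=c\otimes v+v\otimes c$. If $u$ is divergence free, then $L_{\Lambda_u}$ is the linearization of (NS) at $-u$.

Fix an integer $N$ and $\eta>0$. Let $\Theta$ be the closed unit ball of real $N\times N$ matrices in the operator norm. A *family* is a continuous map from $\Theta$ to $C^\infty$, with supports in one compact subset of $O$. Give the quadratic maps $\mathbb R^N\to\mathbb R^N$ a Euclidean norm, and let $Q_0(p)=(p_1^2,\dots,p_N^2)$.

**Definition.** A family of tensor fields, with operators $L_\theta$, is a **model** if the following hold for some $\gamma>0$ and all $\theta\in\Theta$.

**(M1)** $L_\theta$ has no spectrum in
$$\Sigma_\gamma=\{|\sigma|=2\gamma\}\cup\{\operatorname{Re}\sigma\ge0,\ |\sigma|\ge2\gamma\},$$
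and its Riesz projection $\Pi_\theta$ for the disc $|\sigma|<2\gamma$ has rank $N$.

**(M2)** The range of $\Pi_\theta$ has a real basis $e_j$, continuous in $\theta$, in which the matrix $A(\theta)$ of $L_\theta$ satisfies $\|A(\theta)/\gamma-\theta\|<1/2$.

**(M3)** Write $\Pi_\theta=\sum e_j\langle\cdot,e_j^*\rangle$, and define
$$Q_\theta(p)_i=\int_\Omega e\otimes e:\nabla e_i^*,\qquad e=\sum p_je_j.$$
Then $|Q_\theta-Q_0|<\eta$ whenever $A(\theta)=0$.

**Proposition A.** There is a model of the form $v\mapsto\alpha_\theta(x)\,v_d\,n\otimes n$.

**Proposition B.** There is a model of the form $\Lambda_{u_\theta}$ with $\operatorname{div}u_\theta=0$.

## 3. Proof of Proposition A

Write $L[\alpha]v=\mathcal Av+\mathbb P(n\,\partial_d(\alpha v_d))$. Our coefficient $\alpha$ will consist of $N$ pairs of thin plates and a weak background $\alpha_0$. Each pair creates one neutral mode, and the background prescribes the coupling between pairs.

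There are four parameters, chosen in this order:

1. the spacing $\ell\ll1$ between pairs;
2. the gap $\delta\ll1$ within a pair;
3. the plate radius $r\ll1$;
4. a thinness parameter $T\gg1$.

In this section $o(1)$ denotes a quantity that can be made arbitrarily small by such successive choices, uniformly in $\theta$.

### 3.1 Green functions

Let $\mathbb S=\{\operatorname{Re}\sigma\ge0\}\cup\{|\sigma|\le c_0\}$, where $c_0$ is half the first Stokes eigenvalue. Let $E_\sigma$ be the fundamental solution of $\sigma-\Delta$ on $\mathbb R^d$, namely $K_0(\sqrt\sigma|x|)/2\pi$ or $e^{-\sqrt\sigma|x|}/4\pi|x|$. On the negative axis use either branch. Let $E_0$ be the Newtonian kernel. Put
$$G_\sigma=(\nabla\nabla-I\Delta)\frac{E_0-E_\sigma}{\sigma},\qquad S_\sigma=\partial_dG_\sigma n,\qquad k_\sigma=n\cdot S_\sigma .$$
Thus $G_\sigma$ is the free Stokes resolvent kernel. We let $G_0$ be the usual Stokeslet, so that
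$$S_0(x)=c_d\,\frac{x\,(|x|^2-dx_d^2)}{|x|^{d+2}},\qquad c_d>0. \tag{2}$$

The explicit formulas give the following facts. The kernel $k_\sigma$ is odd in $x_d$, and $k_\sigma(\delta x)=\delta^{1-d}k_{\delta^2\sigma}(x)$. Locally away from $0$, the fields $S_\sigma$ and $\sigma S_\sigma$ are bounded with all derivatives, uniformly on $\mathbb S$, and $S_\sigma\to S_0$ as $\sigma\to0$. The series for $E_\sigma$ gives
$$|k_\sigma(x)-k_0(x)|\le C|x_d|/|x|\qquad(|\sigma|\le c_0,\ |x|\le1). \tag{3}$$

Let $\kappa(\sigma)=-k_\sigma(n)$. The same series gives, as $\sigma\to0$,
$$\kappa(0)-\kappa(\sigma)\sim\frac{\sigma\log(1/|\sigma|)}{32\pi}\quad(d=2),\qquad \kappa(0)-\kappa(\sigma)\sim\frac{\sigma}{16\pi}\quad(d=3). \tag{4}$$
In terms of the heat kernel $p_t$, for $\operatorname{Re}\sigma\ge0$,
$$\kappa(\sigma)=(d-1)\int_0^\infty e^{-\sigma t}\int_t^\infty\frac{p_\tau(n)}{4\tau^2}\,d\tau\,dt .$$
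This is the Laplace transform of a positive integrable function. Hence, in that half-plane,
$$|\kappa(\sigma)|<\kappa(0)\quad(\sigma\ne0),\qquad \kappa(\sigma)\to0\quad(|\sigma|\to\infty). \tag{5}$$

Now let $\alpha_0$ be a family with small sup norm, supported in a compact set $Z\subset O$. By the energy estimate, $R(\sigma)=(\sigma-L[\alpha_0])^{-1}:V'\to V$ is bounded uniformly on $\mathbb S$.

**Lemma 3.** For $x,y\in O\setminus Z$,
$$R(\sigma)\mathbb P(n\partial_d\delta_y)(x)=S_\sigma(x-y)+h_\sigma(x,y).$$
On compact sets $h_\sigma$ is bounded in every $C^l$, uniformly in $\sigma\in\mathbb S$ and $\theta$, and $h_\sigma\to h_0$ in every $C^l$ as $\sigma\to0$.

*Proof.* Cut off $S_\sigma(\cdot-y)$ and its pressure, which is independent of $\sigma$, outside a small ball about $y$. Restore zero divergence with the Bogovskiĭ operator on an annulus. The resulting error is a smooth force, bounded in every $C^l$ and convergent as $\sigma\to0$.

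Apply $R(\sigma)$ to this force. The resolvent estimate bounds the velocity in $H^2$ and the pressure in $H^1$. Off $Z$ the pressure solves a Poisson equation with smooth bounded data, so it is locally bounded in every $C^l$. Local energy estimates for $\sigma-\Delta$, which are uniform for $\operatorname{Re}\sigma\ge-c_0$, then give the same for the velocity. Derivatives in $y$ are treated in the same way. ∎

For $\sigma=0$ this argument also applies to the adjoint, and elliptic regularity holds up to the boundary. So $R(0)\mathbb P(n\partial_d\delta_y)$ and $R(0)^*\mathbb P(n\delta_y)$ are smooth on $\overline\Omega\setminus\{y\}$. Near $y$ they differ from $S_0(\cdot-y)$ and $G_0(\cdot-y)n$ by smooth fields.

From now on write
$$H_\sigma=n\cdot h_\sigma,\qquad K_\sigma(x,y)=k_\sigma(x-y)+H_\sigma(x,y).$$

### 3.2 Prescribing the coupling

By (2),
$$|x|^{d+4}\partial_dk_0(x)=c_d\big(|x|^4-4dx_d^2|x|^2+d(d+2)x_d^4\big). \tag{6}$$
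This is positive at $n_1$ and negative at $n_1+n$. Choose a unit vector $\omega\in\operatorname{span}(n_1,n)$ at which it vanishes. Put $k^j(x)=k_0(x-j\omega)$ for $1\le j\le N$.

**Lemma 4.** The functions $k^j\,\partial_dk^i$, $i\ne j$, are linearly independent on $\mathbb R^d\setminus\{\omega,\dots,N\omega\}$.

*Proof.* Suppose $\sum c_{ij}k^j\partial_dk^i=0$. Fix $i$, move the origin to $i\omega$, and let $\varphi=\sum_{j\ne i}c_{ij}k^j$. Multiplying the relation by $|x|^{d+4}$ and using (2) and (6) gives
$$x_d^4\varphi+(x\cdot x)\varphi_1=|x|^{d+4}\varphi_2,$$
with $\varphi,\varphi_1,\varphi_2$ analytic near $0$. After squaring, this identity extends to complex $x$. So $x_d^4\varphi=0$ on the complex cone $x\cdot x=0$ near $0$.

Let $\zeta$ be the complex multiple of $n_1+\sqrt{-1}\,n$ with $2\zeta\cdot\omega=1$. Then $\varphi(t\zeta)=0$ for small real $t$.

With $l=j-i$, the denominator of $k^j(t\zeta)$ is $(l^2-lt)^{(d+2)/2}$. Its numerator at $t=l$ is a nonzero multiple of $(\zeta-\omega)_d^3$. This is nonzero, because $\zeta-\omega$ is a nonzero null vector in the complex span of $n_1$ and $n$.

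Thus $k^j(t\zeta)$ is analytic on the half-line $t/l<1$ and blows up at $t=l$. Continuing in $t$ to the nearest singularity with a nonzero coefficient, on either side of $0$, gives a contradiction unless all $c_{ij}$ vanish. ∎

Let $x_0$ be the centre of $O$, and put $x_j=x_0+\ell j\omega$. Define
$$M_{ij}(\sigma)=\partial_{x_d}K_\sigma(x_i,x_j)\quad(i\ne j),\qquad M_{jj}(\sigma)=\partial_{x_d}H_\sigma(x_j,x_j),$$
where the derivative acts on the first argument.

Let $K^\circ,H^\circ$ be the kernels for $\alpha_0=0$, $\sigma=0$, and let $h=\partial_{x_d}H^\circ(x_0,x_0)$. By Lemma 4 there are test functions $\phi_{ij}$, supported away from the points $j\omega$, that are biorthogonal to the $k^j\partial_dk^i$. Set
$$\alpha_0(x)=-\ell^{d-1}\sum_{i\ne j}(\theta_{ij}+h)\,\phi_{ij}\Big(\frac{x-x_0}{\ell}\Big).$$
Its sup norm is $O(\ell^{d-1})$. For $i\ne j$, the resolvent identity gives
$$M_{ij}(0)=\partial_{x_d}K^\circ(x_i,x_j)+\int\partial_{x_d}K^\circ(x_i,y)\,\alpha_0(y)K_0(y,x_j)\,dy .$$

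The first term is $h+O(\ell)$, by the choice of $\omega$. Replacing $K_0$ by $K^\circ$ in the integral costs at most
$$C\|\alpha_0\,\partial_{x_d}K^\circ(x_i,\cdot)\|_{L^2}\,\|\alpha_0K^\circ(\cdot,x_j)\|_{L^2}=O(\ell^{d-1}).$$
Dropping $H^\circ$ also costs $O(\ell^{d-1})$. By scaling, the remaining integral equals $-\theta_{ij}-h$. With $\mu_j=M_{jj}(0)+\theta_{jj}$, we obtain
$$\operatorname{diag}(\mu)-M(0)=\theta+O(\ell). \tag{7}$$

### 3.3 Plates with negligible self-interaction

Take smooth probability densities $\chi$ on $\mathbb R^{d-1}$, radial and compactly supported, and $\psi$ on $\mathbb R$, compactly supported in $(1,2)$. Put
$$\chi_r(x')=r^{1-d}\chi(x'/r),\qquad \psi_T(t)=\frac1{Tt}\,\psi\Big(\frac{\log(1/t)}T\Big)\mathbf 1_{t>0},\qquad \rho(x)=\chi_r(x')\psi_T(x_d).$$
This is a smooth probability density supported in $0<x_d<e^{-T}$. Its mass is spread over many scales in $x_d$, which is the reason for the next lemma.

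**Lemma 5.** Fix $r$. As $T\to\infty$, the norm of $f\mapsto k_\sigma*(\rho f)$ on $L^2(\rho)$ tends to zero, uniformly in $\sigma\in\mathbb S$. For $\sigma=0$ the same holds on $L^4(\rho)$.

*Proof.* For $|\sigma|\le c_0$, (3) shows that the Hilbert–Schmidt norm of the contribution of $k_\sigma-k_0$ tends to zero. So assume $\operatorname{Re}\sigma\ge0$.

Take the Fourier transform in $x'$, at a frequency of length $\xi$. With $b=\sqrt{\xi^2+\sigma}$ we have $\operatorname{Re}b\ge\xi$, and therefore
$$|\hat k_\sigma(\xi,t)|=\xi^2\,\frac{|e^{-\xi|t|}-e^{-b|t|}|}{2|b-\xi|\,|b+\xi|}\le\tfrac14\,\xi|t|e^{-\xi|t|}.$$
For $t>t'>0$ we have $\psi_T(t)\le C/(T(t-t'))$. Hence
$$\iint|\hat k_\sigma(\xi,t-t')|^2\psi_T(t)\psi_T(t')\,dt\,dt'\le\frac CT\int_0^\infty(\xi u)^2e^{-2\xi u}\frac{du}u\le\frac CT .$$
By Plancherel, the $L^2(\rho)$ operator norm is at most $Cr^{1-d}T^{-1/2}$.

Finally, $|k_0(x)|\le C|x_d|/|x|^d$ bounds the $L^\infty$ operator norm by $Cr^{1-d}$. Interpolation gives the $L^4$ statement. ∎

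### 3.4 The spectrum

Place $2N$ plates, indexed by $a=(j,\pm)$, at the points $x_a=x_j\pm\delta n/2$. Put $\rho_a=\rho(\cdot-x_a)$ and
$$\alpha=\alpha_0+\sum_a\alpha_a\rho_a,\qquad \frac1{\alpha_{(j,\pm)}}=\mp\big(\delta^{1-d}\kappa(0)-\delta\mu_j\big). \tag{8}$$
We show that this family is a model. Write $L=L[\alpha]$.

On $\mathcal H=\bigoplus_aL^2(\rho_a)$, let $\mathbf a=\operatorname{diag}(\alpha_a)$. Define $\mathcal Bf=\mathbb P(n\,\partial_d\sum\rho_af_a)$, and let $\mathcal Cv\in\mathcal H$ be the restriction of $v_d$ to the plates. Then $L=L[\alpha_0]+\mathcal B\mathbf a\mathcal C$. Put
$$\mathcal D(\sigma)=\mathbf a^{-1}-\mathcal CR(\sigma)\mathcal B.$$
Wherever $\mathcal D$ is invertible,
$$(\sigma-L)^{-1}=R+R\mathcal B\mathcal D^{-1}\mathcal CR,\qquad \mathbf a\mathcal C(\sigma-L)^{-1}\mathcal B\mathbf a=\mathcal D^{-1}-\mathbf a. \tag{9}$$

The operator $\mathcal CR\mathcal B$ has kernel $K_\sigma$. Fix $\delta$, and take $r$ small and then $T$ large. By Lemmas 3 and 5, this operator is arbitrarily close in norm, uniformly on $\mathbb S$, to a matrix acting on the averages $\bar f_a=\int f_a\rho_a$. The entries of that matrix are $K_\sigma(x_a,x_{a'})$ for $a\ne a'$ and $H_\sigma(x_a,x_a)$ on the diagonal. Within a pair, the singular part is
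$$k_\sigma(\pm\delta n)=\mp\delta^{1-d}\kappa(\delta^2\sigma).$$

On the domain of $\mathcal D$ use coordinates $(p,q,f^\circ)$, where $\bar f_{(j,\pm)}=p_j\pm q_j$ and $f^\circ=f-\bar f$. For an element $w$ of the target use the coordinates
$$\frac{\bar w_{(j,-)}-\bar w_{(j,+)}}{2\delta},\qquad -\frac{\delta^{d-1}}2\big(\bar w_{(j,-)}+\bar w_{(j,+)}\big),\qquad \mathbf aw^\circ. \tag{10}$$
Insert (8) and Taylor-expand the smooth kernels. In these coordinates, uniformly on $\mathbb S$,
$$\mathcal D(\sigma)=\begin{pmatrix}\beta(\sigma)-\operatorname{diag}(\mu)+M(\sigma)&0&0\\0&\kappa(0)+\kappa(\delta^2\sigma)&0\\0&0&I\end{pmatrix}+o(1), \tag{11}$$
where
$$\beta(\sigma)=\delta^{-d}\big(\kappa(0)-\kappa(\delta^2\sigma)\big).$$

By (4) and (5), the lower two blocks are uniformly invertible. Let $F(\sigma)$ be the resulting $N\times N$ Schur complement. It equals the first block up to $o(1)$. It is holomorphic for $|\sigma|<c_0$, because $R$ is.

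Set $\gamma=16\pi/\log(1/\delta)$ if $d=2$, and $\gamma=16\pi\delta$ if $d=3$. By (4), $\beta(\gamma z)\to z$ locally uniformly as $\delta\to0$. By (4) and (5), for each $z_0>0$,
$$\liminf_{\delta\to0}\ \inf\{|\beta(\sigma)|:\sigma\in\mathbb S,\ |\sigma|\ge z_0\gamma\}\ge z_0 .$$
The matrix $M$ is bounded on $\mathbb S$. So for a large $z_0$, independent of $\delta$, $F$ is invertible when $|\sigma|\ge z_0\gamma$. Since $M$ is continuous at $0$, (7) gives
$$F(\gamma z)=z-\theta+o(1)\qquad(|z|\le z_0). \tag{12}$$
Thus $F$ is invertible on $\Sigma_\gamma$, and $L$ has no spectrum there. By Rouché's theorem, $\det F$ has exactly $N$ zeros in $|\sigma|<2\gamma$.

By (9), $\Pi v=\oint U(\sigma)F(\sigma)^{-1}\varphi_v(\sigma)\,d\sigma$, with $U$ and $\varphi_v$ holomorphic in the disc. This depends only on the class of $\varphi_v$ modulo $F\cdot(\text{holomorphic functions})$. By the Smith normal form, that quotient has dimension $N$. Hence $\operatorname{rank}\Pi\le N$.

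Let $\mathbf p(v)$ be the $p$-coordinate of $\mathbf a\mathcal Cv$. For $y\in\mathbb R^N$, let $\iota y\in\mathcal H$ equal $\mp\delta y_j$ on plate $(j,\pm)$, so that its coordinates (10) are $(y,0,0)$. The $p$-coordinate of $\mathcal D^{-1}\iota y$ is $F^{-1}y$. Integrating (9) over $|\sigma|=2\gamma$ and using (12), we get
$$\mathbf p\,\Pi\,\mathcal B\mathbf a\iota=\gamma(I+o(1)),\qquad \mathbf p\,L\Pi\,\mathcal B\mathbf a\iota=\gamma^2(\theta+o(1)). \tag{13}$$
So $\Pi$ has rank $N$, and $\mathbf p$ is an isomorphism on its range. Let $e_j$ be the preimages of the standard basis. They are real and continuous in $\theta$, and $A(\theta)=\gamma(\theta+o(1))$. This proves (M1) and (M2).

### 3.5 The quadratic term

Suppose $A(\theta)=0$. Let $e=\sum p_je_j$ with $|p|\le1$, and let $e^*=e_i^*$. Put
$$f=\mathbf a\mathcal Ce,\qquad g=\mathbf a\mathcal B^*e^*=(-\alpha_a\partial_de^*_d)_a .$$
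Then $e=R(0)\mathcal Bf$ and $e^*=R(0)^*\mathcal C^*g$. Hence $\mathcal D(0)f=0$ and $\mathcal D(0)^*g=0$.

The coordinates of $g$ dual to (10) are
$$\delta(\bar g_{(j,-)}-\bar g_{(j,+)}),\qquad-\delta^{1-d}(\bar g_{(j,-)}+\bar g_{(j,+)}),\qquad \mathbf a^{-1}g^\circ.$$
By (13), the first is $\gamma(\delta_{ij}+o(1))$. By (11), the other two are then $o(\gamma)$. Likewise $q$ and $f^\circ$ are $o(1)$. So $f$ and $g$ are bounded in $\mathcal H$ for fixed $\delta$, and
$$\bar f_{(j,\pm)}=p_j+o(1),\qquad \bar g_{(j,\pm)}=\mp\frac\gamma{2\delta}\big(\delta_{ij}+o(1)\big). \tag{14}$$

**Lemma 6.** Fix $\ell$ and $\delta$. There are numbers $I_r>0$, independent of $\theta$, such that
$$\int e\otimes e:\nabla e^*=d\,I_r\Big(\sum_a\frac{\bar f_a^2\,\bar g_a}{\alpha_a}+o(1)\Big)$$
as first $T\to\infty$ and then $r\to0$.

*Proof.* Outside the balls $B_a=B(x_a,\delta/4)$ the integrand is bounded. Fix $a$ and move $x_a$ to the origin. By the remark after Lemma 3, in $B_a$ we have
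$$e=S_0*(\rho f_a)+w,\qquad e^*=G_0n*(\rho g_a)+w^*,$$
where $w,w^*$ are divergence free and bounded in $C^3$. Therefore
$$f_a=\alpha_a\big(k_0*(\rho f_a)+w_d\big),\qquad g_a=-\alpha_a\big(k_0*(\rho g_a)+\partial_dw_d^*\big).$$
By Lemma 5, as $T\to\infty$ these functions differ by $o(1)$ in $L^4(\rho)$ from
$$\tilde f(x')=\alpha_aw_d(x',0),\qquad \tilde g(x')=-\alpha_a\partial_dw^*_d(x',0).$$

*Flattening the plate.* Let $J=|x|^{1-d}\mathbf 1_{|x|<1}$, which dominates $S_0$ and $\nabla G_0$ up to a constant. Regard $\chi_r$ as a measure on $\{x_d=0\}$. For fixed $r$, $J*\chi_r$ has only a logarithmic singularity. So $J*\rho$ is bounded in $L^9$, uniformly in $T$. Hölder's inequality gives
$$J*(\rho|\varphi|)\le(J*\rho)^{3/4}\big(J*(\rho|\varphi|^4)\big)^{1/4},$$
and hence $\|J*(\rho|\varphi|)\|_{L^3}\le C_r\|\varphi\|_{L^4(\rho)}$.

By this bound and the continuity of translations in $L^3$, we may replace $\rho f_a$ and $\rho g_a$ by the flat layers $\chi_r\tilde f$ and $\chi_r\tilde g$. The error tends to zero as $T\to\infty$. It does so uniformly, since $\tilde f,\tilde g$ are bounded in $C^1$.

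*Expanding the integrand.* Under the reflection $x_d\mapsto-x_d$, the field $S_0*(\chi_r\tilde f)$ is equivariant, while $G_0n*(\chi_r\tilde g)$ is anti-equivariant. So the term with three singular factors integrates to zero. Terms with at most one singular factor contribute $O(1)$.

The terms with two singular factors are bounded by a multiple of $J_r=\int_{B_a}(J*\chi_r)^2$. This is of order $\log(1/r)$ for $d=2$ and of order $1/r$ for $d=3$. Freezing the smooth factors at the origin costs $o(J_r)$. With $U=G_0n*\chi_r$ and $u=\partial_dU$, what remains is
$$\bar f_a^2\int_{B_a}u\otimes u:\nabla w^*(0)+\bar f_a\bar g_a\int_{B_a}\Big[w(0)\cdot(u\cdot\nabla U)+u\cdot\big(w(0)\cdot\nabla U\big)\Big]. \tag{15}$$

By symmetry in $x'$, $\int_{B_a}u\otimes u=\operatorname{diag}(I_r,\dots,I_r,I_r')$. We have $u=S_0+O(r|x|^{-d})$ for $|x|\ge Cr$, and the first component of $S_0$ is not identically zero. So $I_r\asymp J_r\to\infty$.

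Since $\operatorname{div}w^*=0$, the first integral in (15) equals $(I_r'-I_r)\,\partial_dw_d^*(0)$. In the second integral, the first summand is a divergence and contributes $O(1)$. By symmetry in $x'$, the second summand contributes
$$w_d(0)\int_{B_a}|u|^2=w_d(0)\big((d-1)I_r+I_r'\big).$$
Finally, $w_d(0)=\bar f_a/\alpha_a+o(1)$ and $\partial_dw_d^*(0)=-\bar g_a/\alpha_a+o(1)$. The terms in $I_r'$ cancel, and the lemma follows. ∎

By (8), (14) and Lemma 6,
$$Q_\theta=d\,I_r\,\gamma\,\delta^{-d}\kappa(0)\,\big(Q_0+o(1)\big).$$
Dividing every $e_j$ by the positive prefactor leaves $A(\theta)$ unchanged and gives (M3). This proves Proposition A. ∎

## 4. Proof of Proposition B

### 4.1 A homogenization lemma

Let $W(x,y)=\sum_kW_k(x)e^{ik\cdot y}$ be real, where the sum is over finitely many $k\in\mathbb R^d\setminus\{0\}$ and the $W_k$ are families of complex tensor fields. Write $\langle\cdot\rangle$ for the mean in $y$. Let $\mathcal G$ annihilate constants, and for $k\neq0$ put
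$$\mathcal G(be^{ik\cdot y})=|k|^{-2}\Big(b-\frac{b\cdot k}{|k|^2}\,k\Big)e^{ik\cdot y}.$$
For a matrix $E$ independent of $y$, define recursively
$$E_0=E,\qquad Z_i=-\mathcal G(W^TE_{i-1}),\qquad E_i=\nabla_yZ_i .$$
Then, for suitable trigonometric polynomials $\pi_i$,
$$-\Delta_yZ_i+W^TE_{i-1}=\langle W^TE_{i-1}\rangle+\nabla_y\pi_i. \tag{16}$$

**Lemma 7.** Let $j\in\{2,3\}$. If $j=3$, assume that $\langle W^TE_1\rangle=0$ for all $E$. Define $\Gamma$ by $\Gamma^TE=\langle W^TE_{j-1}\rangle$. Let $W_\lambda$ be families of tensor fields such that
$$W_\lambda-\lambda^{1-1/j}W(x,\lambda x)\to0\quad\text{uniformly as }\lambda\to\infty.$$
If $\Lambda+\Gamma$ is a model, then so is $\Lambda+W_\lambda$ for large $\lambda$.

*Proof.* Write $L=L_{\Lambda+\Gamma}$, $L_\lambda=L_{\Lambda+W_\lambda}$ and $\epsilon=\lambda^{-1/j}$. We claim that, for $1<p<\infty$,
$$\|(\sigma-L_\lambda^*)^{-1}-(\sigma-L^*)^{-1}\|_{L^p\to W^{1,p}}\to0, \tag{17}$$
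uniformly in $\sigma\in\Sigma_\gamma$ and $\theta$.

Let $g$ be solenoidal with $\|g\|_{L^p}=1$, and let $z_0=(\sigma-L^*)^{-1}g$. Sectoriality and (M1) give
$$(1+|\sigma|)^{1/2}\|z_0\|_{W^{1,p}}+\|z_0\|_{W^{2,p}}\le C.$$
It suffices to find $z$, linear in $g$, with
$$\|z-z_0\|_{W^{1,p}}+\|(\sigma-L_\lambda^*)z-g\|_{L^p}\to0\quad\text{uniformly}. \tag{18}$$
Indeed, a Neumann series then gives a right inverse. It is the inverse, because $\sigma-L_\lambda^*$ has index zero.

If $|\sigma|\ge\lambda^2$, take $z=z_0$. The residual is $O(\lambda\epsilon|\sigma|^{-1/2})=O(\epsilon)$.

If $|\sigma|\le\lambda^2$, let $E(x)$ be the mollification of $\nabla z_0$ at scale $1/\lambda$. In $L^p(O)$,
$$\|E-\nabla z_0\|\le C\lambda^{-1},\qquad\|\nabla^{l+1}E\|\le C\lambda^{l},\qquad\|\nabla^lE\|\le C\lambda^l(1+|\sigma|)^{-1/2}\qquad(l\ge0).$$
Form the $Z_i$ from this $E(x)$, and take
$$z=z_0+\lambda^{-1}\sum_{i=1}^j\epsilon^iZ_i(x,\lambda x),$$
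with the following correction. Each term $\lambda^{-1}b(x)e^{i\lambda k\cdot x}$ has $b\cdot k=0$, and we replace it by
$$\frac1{i\lambda^2|k|^2}\operatorname{div}\big[(b\otimes k-k\otimes b)e^{i\lambda k\cdot x}\big].$$
This field is divergence free and supported in $O$. It differs from the original term by a term of size $\lambda^{-2}|\nabla b|$.

The bounds on $E$ show that $\|z-z_0\|_{W^{1,p}}$ and $|\sigma|\,\|z-z_0\|_{L^p}$ are $O(\epsilon)$. They also give, in $L^p$,
$$-\Delta(z-z_0)=-\sum_{i=1}^j\lambda\epsilon^i\Delta_yZ_i+O(\epsilon),$$
$$W_\lambda^T\nabla z=\sum_{i=1}^{j+1}\lambda\epsilon^iW^TE_{i-1}+o(1).$$
Since $\lambda\epsilon^j=1$, the term $i=j+1$ is $O(\epsilon)$. Also, $\lambda\epsilon^i(\nabla_y\pi_i)(x,\lambda x)$ is a gradient up to $O(\epsilon)$. By (16), the two expressions therefore add up to $\Gamma^T\nabla z_0$, plus a gradient, plus $o(1)$. This proves (18), and hence (17).

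Now integrate (17) over $|\sigma|=2\gamma$, with $p=3$ and $p=3/2$. The adjoint projections converge from $L^3$ to $W^{1,3}$. By duality, $\Pi_\lambda\to\Pi$ and $L_\lambda\Pi_\lambda\to L\Pi$ in norm on $L^3$.

So the ranks agree for large $\lambda$. The bases $\Pi_\lambda e_j$ converge in $L^3$, and their dual bases converge in $W^{1,3}$. Hence $A(\theta)$ and $Q_\theta$ converge uniformly. Since $\Theta$ is compact, (M1)–(M3) persist. ∎

### 4.2 Two applications

Call a family $\Gamma$ *removable* if, whenever $\Lambda+\Gamma$ is a model, $\Lambda+\Lambda_u$ is a model for some divergence-free family $u$. Sums of removable families are removable, since we can remove the summands one at a time.

Let $\mathcal R$ be the set of constant tensors $\Gamma$ such that $a\Gamma$ is removable for every scalar family $a$. It is a vector space. It contains the tensors $v\mapsto(b\cdot v)I$, which only change the pressure. By Proposition A, it suffices to show that $\mathcal R$ contains $v\mapsto v_d\,n\otimes n$.

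Below, $\bar E=E+E^T$, so that $\Lambda_c^TE=\bar Ec$. Given $a$, let $\chi\in C_c^\infty(O)$ equal $1$ on its supports.

**Step 1: every constant $\Lambda_c$ lies in $\mathcal R$.** In the $(x_1,x_2)$-plane take
$$k_1=(2,0),\qquad k_2=(-1,2),\qquad k_3=(-1,-2).$$
These sum to zero. Let $a_1=a$, $a_2=a_3=\chi$, and
$$u_\lambda=\lambda^{-1/3}\nabla^\perp\sum_l a_l\sin(\lambda k_l\cdot x),$$
where $\perp$ is rotation by a right angle in that plane. We apply Lemma 7 with $j=3$, $W_\lambda=\Lambda_{u_\lambda}$ and $W=\Lambda_w$, where $w=\sum a_lk_l^\perp\cos(k_l\cdot y)$.

If $d=3$, the out-of-plane components of the $Z_i$ decouple. They contribute $\langle w\cdot\nabla_y(Z_i)_3\rangle=0$ to the means. So we may compute in the plane.

Let $(p,q,r)$ be a permutation of $(k_1,k_2,k_3)$. The wave $p^\perp e^{ip\cdot y}$ produces
$$Z_1=-b\,p^\perp e^{ip\cdot y},\qquad b=\frac{p^\perp\cdot\bar Ep^\perp}{|p|^4}.$$
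Its interaction with $p^\perp e^{-ip\cdot y}$ is $-ib|p|^2p$, which cancels against its conjugate. Thus $\langle W^TE_1\rangle=0$.

Its interaction with $q^\perp e^{iq\cdot y}$ is $-ib\,[(p\cdot q^\perp)p^\perp+(p\cdot q)p]\,e^{-ir\cdot y}$. This produces
$$Z_2=ib\,(p\cdot q^\perp)\frac{|q|^2-|r|^2}{|r|^4}\,r^\perp e^{-ir\cdot y}.$$
The interaction of $Z_2$ with $r^\perp e^{ir\cdot y}$ is the constant vector
$$b\,(p\cdot q^\perp)\,(|q|^2-|r|^2)\,\frac r{|r|^2}.$$

Summing over permutations and conjugates, $\Gamma$ is a fixed nonzero multiple of $a\Gamma_0$, where
$$\Gamma_0v=\sum_l(\xi_l\cdot v)\frac{k_l^\perp\otimes k_l^\perp}{|k_l|^2},\qquad \xi_1=\frac{|k_2|^2-|k_3|^2}{|k_1|^2}\Big(\frac{k_2}{|k_2|^2}+\frac{k_3}{|k_3|^2}\Big),$$
and $\xi_2,\xi_3$ are defined cyclically. Explicitly,
$$\xi_1=0,\qquad\xi_2=\tfrac1{50}(3,-4),\qquad\xi_3=-\tfrac1{50}(3,4).$$
By Lemma 7, $\mathcal R$ contains $\Gamma_0$. Rotating and reflecting the waves shows that it contains the whole $O(d)$-orbit of $\Gamma_0$.

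Let $^\circ$ denote the traceless part of a matrix. Then
$$\sum_i(\Gamma_0n_i)^\circ n_i=\sum_l\Big(\frac{(\xi_l\cdot k_l^\perp)k_l^\perp}{|k_l|^2}-\frac{\xi_l}d\Big)=\Big(\frac2{125}+\frac4{25d}\Big)n_2\ne0.$$
So $\Gamma_0^\circ$ is not orthogonal to $\Lambda_{n_2}^\circ$.

Up to a scalar, $c\mapsto\Lambda_c^\circ$ is the only $O(d)$-equivariant linear map from $\mathbb R^d$ to tensors with traceless values. This is because isotropic 4-tensors that are symmetric and traceless in two given indices form a line. The orthogonal projection onto the span of the orbit of $\Gamma_0^\circ$ is equivariant. It therefore multiplies all $\Lambda_c^\circ$ by one scalar, which is $0$ or $1$. By the computation above, the scalar is $1$. Hence $\Lambda_c\in\mathcal R$.

**Step 2.** For $m\in\{n_1,\dots,n_{d-1}\}$, apply Lemma 7 with $j=2$ and
$$W=a\cos(m\cdot y)\,\Lambda_n+\chi\sin(m\cdot y)\,\Lambda_m,\qquad W_\lambda=\lambda^{1/2}W(x,\lambda x).$$
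Each $W_\lambda$ is removable by Step 1, so $\Gamma$ is removable. Here
$$\bar E_1=Z'\otimes m+m\otimes Z',\qquad Z'=(I-m\otimes m)\big(a\sin(m\cdot y)\,\bar En-\chi\cos(m\cdot y)\,\bar Em\big).$$
Thus $\langle W^TE_1\rangle=\frac a2\,[\bar En-2(m\cdot\bar En)m]$, that is,
$$\Gamma v=\tfrac a2\,\big[\Lambda_nv-2(v\cdot m)\Lambda_nm\big].$$
So $v\mapsto(v\cdot m)\Lambda_nm$ lies in $\mathcal R$. Finally,
$$2v_d\,n\otimes n=\Lambda_nv-\sum_{i<d}v_i\,\Lambda_nn_i .$$
This proves Proposition B. ∎

## 5. Proof of Theorem 1

### 5.1 Slow manifolds

We use the standard slow manifold theorem in the following form. Parameters are included in $y$.

**Lemma 8.** Let $W_1\subset W_0$ be Hilbert spaces, and let $\mathcal L$ generate an analytic semigroup with
$$\|e^{t\mathcal L}\|_{W_1\to W_1}\le Me^{-bt},\qquad\|e^{t\mathcal L}\|_{W_0\to W_1}\le Mt^{-3/4}e^{-bt},\qquad b>0.$$
Let $B\Subset B'$. Consider
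$$\dot y=F(y,w),\qquad\dot w=K\mathcal Lw+G(y,w),$$
where $F$ and the $W_0$-valued map $G$ are bounded by $M$ in $C^{r+3}$ on $B'\times\{\|w\|_{W_1}<1\}$. If $K\ge K_0(M,b,r,B,B')$, then this system $r$-carries a field $Y$ with $\|Y-F(\cdot,0)\|_{C^r(B)}<1/r$.

*Proof.* Cut off $F$ and $G$ outside a neighbourhood of $\overline B\times\{0\}$. We have
$$\int_0^\infty\|e^{Kt\mathcal L}\|_{W_0\to W_1}\,e^{bKt/2}\,dt=O(1/K).$$
So for large $K$ the invariant manifold theorem [H, §6.1] gives an invariant graph $w=h(y)$ with $\|h\|_{C^{r+2}}=O(1/K)$ and
$$\|w(t)-h(y(t))\|\le Ce^{-bKt/2}\|w(0)-h(y(0))\|.$$
Put $\Phi(y)=(y,h(y))$ and $Y=F\circ\Phi$, and let $\varphi_t$ be the flow of $Y$.

For a solution starting at $u=(y,w)$, the derivative of $\varphi_{-t}(y(t))$ is
$$\xi_t(u)=D\varphi_{-t}(y(t))\,\big[F(y(t),w(t))-F(y(t),h(y(t)))\big].$$
On bounded sets this is $O(e^{(C-bK/2)t})$. By the variational equations and Gronwall's inequality, its $C^{r+1}$ norm in $u$ is $O(e^{Ct})$, with $C$ independent of $K\ge1$. By interpolation, its $C^r$ norm decays exponentially when $K$ is large.

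Hence $Pu=\lim_{t\to\infty}\varphi_{-t}(y(t))$ is $C^r$, with bounded derivatives on bounded sets. It intertwines the two flows, satisfies $P\Phi=\mathrm{id}$, and obeys $|Pu-y|\le C\|w-h(y)\|$. This gives (1). Finally, restrict to the part of $P^{-1}(B)$ where the cutoff is inactive. ∎

Call $X$ *realizable* if the conclusion of Theorem 1 holds for all $B$ and $r$. Realizability is preserved under $C^\infty_{\rm loc}$ limits and under diffeomorphisms that preserve $s$.

Carrying is transitive. Take $\Phi=\Phi_1\Phi_2$ and $P=P_2P_1$; then (1) follows from the triangle inequality and the Lipschitz bounds. Since Lemma 8 is uniform in $F$ and $G$, it gives the following principle.

> **(∗)** Suppose the systems $\dot y=F_K(y,w)$, $\dot w=-Kw+G_K(y,w)$ are realizable for all large $K$. If $F_K,G_K$ are bounded in $C^\infty_{\rm loc}$ and $F_K(\cdot,0)=X$, then $X$ is realizable.

### 5.2 Quadratic fields

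Let
$$X(y,s)=q(y)+A_0y+c(s), \tag{19}$$
with $q$ homogeneous quadratic and $c$ affine. Put $N=m+m(m+1)/2$, and define $J:\mathbb R^m\to\mathbb R^N$ by
$$Jy=\big((y_i)_i,\ (2y_i)_i,\ (y_i+y_j)_{i<j}\big).$$
The components of $Jy+Q_0(Jy)$ form a basis of the polynomials of degree at most two without constant term. Choose $\eta$ so that this remains true for every $Q$ with $|Q-Q_0|\le\eta$.

For such $Q$ there is a unique linear map $\pi_Q:\mathbb R^N\to\mathbb R^m$, continuous in $Q$, with
$$\pi_QJ=I,\qquad\pi_QQ(Jy)=q(y).$$
Define
$$A_{Q,K}=JA_0\pi_Q-K(I-J\pi_Q),\qquad X_{Q,K}(p,s)=Q(p)+A_{Q,K}\,p+Jc(s).$$
In the coordinates $y=\pi_Qp$ and $w=[p]\in\mathbb R^N/J\mathbb R^m$, this field reads
$$\dot y=\pi_QQ(p)+A_0y+c(s),\qquad\dot w=-Kw+[Q(p)].$$
At $w=0$ the first equation is (19). By (∗), it suffices to show that for each $K$ some $X_{Q,K}$ with $|Q-Q_0|\le\eta$ is realizable.

Take the model of Proposition B. Let $\hat Q_\theta$ be the point of the closed $\eta$-ball about $Q_0$ nearest to $Q_\theta$. By (M2), for small $\varepsilon>0$ the continuous map
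$$\theta\mapsto\theta-\gamma^{-1}\big(A(\theta)-\varepsilon A_{\hat Q_\theta,K}\big)$$
sends $\Theta$ to itself. Brouwer's theorem gives $\theta_\varepsilon$ with $A(\theta_\varepsilon)=\varepsilon A_{\hat Q_{\theta_\varepsilon},K}$.

Along a sequence $\varepsilon\to0$ we have $\theta_\varepsilon\to\theta_*$, and $A(\theta_*)=0$. By (M3), $Q:=Q_{\theta_*}$ equals $\hat Q_{\theta_*}$. Hence $A(\theta_\varepsilon)/\varepsilon\to A_{Q,K}$.

There are mean-zero fields $\phi_j\in C_c^\infty(O;\mathbb R^d)$ with $\langle\phi_j,e_i^*(\theta_*)\rangle=\delta_{ij}$. Otherwise some nonzero $z\in\ker L^*_{\theta_*}$ would be constant on $O$. Then $\Lambda^T\nabla z=0$, so $\mathcal Az=0$ and $z=0$, a contradiction.

Let $\bar u=-u_{\theta_\varepsilon}$, and take the force
$$-\Delta\bar u+\bar u\cdot\nabla\bar u+\varepsilon^2\Big(\sum_j(Jc(s))_j\,\phi_j+\tilde f\Big),\qquad\|\tilde f\|_{L^2}<\varepsilon .$$
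This has the form required in Theorem 1, with $\tilde f$ parametrizing $\mathcal N$.

Write $u=\bar u+\varepsilon v$ and $v=\sum p_je_j+w$, where $\Pi w=0$ and all spectral objects are taken at $\theta_\varepsilon$. In the time variable $\varepsilon t$, (NS) becomes
$$\dot p_i=\varepsilon^{-1}(A(\theta_\varepsilon)p)_i+\langle\mathcal F,e_i^*\rangle,\qquad\dot w=\varepsilon^{-1}Lw+(I-\Pi)\mathcal F,$$
where
$$\mathcal F=\mathbb P\Big(-\operatorname{div}(v\otimes v)+\sum_j(Jc(s))_j\phi_j+\tilde f\Big).$$

For $d\le3$, $\mathcal F$ is a continuous quadratic polynomial from $V\times\mathbb R^k$ to $D((-\mathcal A)^{-1/4})$. Let $W_1$ and $W_0$ be the kernels of $\Pi$ in $V$ and in $D((-\mathcal A)^{-1/4})$. By (M1), the spectrum of $L$ on these spaces lies in the open left half-plane. By sectoriality and continuity in $\theta$, the semigroup bounds of Lemma 8 hold uniformly near $\theta_*$.

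At $w=0$ the equation for $p$ converges to $X_{Q,K}$ as $\varepsilon\to0$. Lemma 8, with large parameter $1/\varepsilon$, shows that $X_{Q,K}$ is realizable. So every field (19) is realizable.

### 5.3 All fields

Let $X(y,s)$ be any polynomial of degree at most two. The system
$$\dot y=X(y,z),\qquad\dot z=K(s-z)$$
has the form (19). With $w=z-s$, (∗) shows that $X$ is realizable.

Now let $X$ have degree $D\ge3$ in $\xi=(y,s)$. Write $X(\xi)=\tilde X(\xi,\xi\otimes\xi)$ with $\deg\tilde X\le D-1$. By induction,
$$\dot y=\tilde X(\xi,z),\qquad\dot z=K(\xi\otimes\xi-z)$$
is realizable. In the variable $w=z-\xi\otimes\xi$ it has the form in (∗), with $F$ and $G$ independent of $K$. So $X$ is realizable.

Polynomials are dense in $C^\infty_{\rm loc}$, and Theorem 1 follows. ∎

## 6. Proof of Corollary 2

Let $\mathcal K\subset B$ be compact and forward invariant for $Y$. By (1), a solution that starts close enough to $\Phi(\mathcal K)$, with $Pu(0)\in\mathcal K$, never leaves $U$. It is bounded in $V$, hence global also when $d=3$, and it converges exponentially to the solution $\Phi Pu(t)$. So $\Phi$ maps attractors of $Y$ to attractors of (NS) with open basins in $V$.

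**(a)** Embed the manifold in some $\mathbb R^m$, and let $X$ contract its normal fibres. Normally hyperbolic attracting manifolds persist under $C^1$-small perturbations [HPS].

**(b)** Embed in $\mathbb R^m$ $k$ disjoint copies of the suspension of a hyperbolic automorphism of $\mathbb T^{2k}$ with $k$ expanding directions. Extend the flow so that it contracts normally. This gives $k$ transitive hyperbolic attractors, and they persist for $Y$ by structural stability.

Take $r\ge2$. By Bowen and Ruelle [BR], each attractor carries an SRB measure that describes the time averages of Lebesgue-almost every point of its basin. Its entropy is the sum of its $k$ positive Lyapunov exponents.

It remains to check that the push-forward of this measure by $\Phi$ is physical. Since $P\Phi=\mathrm{id}$, the map $P$ is a submersion near $\Phi(B)$. Fix a nondegenerate Gaussian measure on $V$. Its Cameron–Martin space is dense, so locally we can choose $m$ Cameron–Martin directions on whose span $DP$ is invertible. The conditional measures along that span are absolutely continuous. By Fubini's theorem, preimages under $P$ of Lebesgue-null sets are Gaussian-null near $\Phi(B)$.

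**(c)** We use the theorem of Newhouse and Robinson [N, R]. If a $C^3$ one-parameter family of surface diffeomorphisms nondegenerately unfolds a quadratic homoclinic tangency of a dissipative saddle, then some members of the family have infinitely many sinks.

Choose $X(\cdot,s)$ on $\mathbb R^3$ with such a family of return maps. The hypothesis is open, so $Y(\cdot,s)$ satisfies it when $r$ is large. For a suitable $s$, the force $f_0+sg_1$ therefore gives infinitely many attracting periodic orbits. ∎
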